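# Character sheaves are Shintani descents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over $\mathbb F_q$, with Frobenius map $F$. We prove that, for $m$ sufficiently divisible, the Shintani descents of the $F$-stable irreducible characters of $G(\mathbb F_{q^m})$ are, up to roots of unity, the characteristic functions of the $F$-stable character sheaves. This is Lusztig's conjecture on almost characters, in its Shintani descent form, with no restriction on the centre, the characteristic or $q$. We also bound the denominators of the transition matrix to the irreducible characters, and remove the hypothesis on $q$ from Lusztig's comparison of twisted induction with induction of character sheaves.

## 1. Introduction

The class functions on $G^F$ have two natural orthonormal bases: the irreducible characters, and the characteristic functions $\chi_A$ of the $F$-stable character sheaves $A$. Lusztig's conjecture [L1, Ch. 13] relates them. It says that the $\chi_A$ are, up to scalars, the *almost characters*.

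For an arbitrary connected group, almost characters are defined by Shintani descent [S1] (see also [D]). Let $\rho$ be an $F$-stable irreducible character of $G^{F^m}$. Extend it to a character $\tilde\rho$ of $G^{F^m}\rtimes\mathbb Z/m$, where the generator acts by $F$. The Shintani descent of $\rho$ is the class function on $G^F$ given by
$$\operatorname{Sh}_m(\rho)\big(aF^m(a)^{-1}\big)=\tilde\rho\big(a^{-1}F(a)\cdot F\big)\qquad (a\in G,\ aF^m(a)^{-1}\in G^F).$$
It is well defined up to a root of unity. The almost characters are these functions for $m$ sufficiently divisible. Another common convention differs from ours by inversion on $G$. This does not matter, since inversion permutes the character sheaves.

**Theorem A.** *Let $G$ be any connected reductive group over $\mathbb F_q$. There is an integer $m_0\geq1$ such that, for every positive multiple $m$ of $m_0$, there is a bijection $A\mapsto\rho_A$ from the $F$-stable character sheaves of $G$ to the $F$-stable irreducible characters of $G^{F^m}$ with*
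$$\operatorname{Sh}_m(\rho_A)=\zeta_A\,\chi_A .$$
*Here $\chi_A$ has Lusztig's normalization and $\zeta_A$ is a root of unity.*

**Previous results.** Shoji [S2] proved the conjecture when the centre of $G$ is connected, with scalars of absolute value one. His mild restriction on the characteristic is removed by [L5]. In that case the Shintani descents are also the almost characters defined by Fourier matrices in [L1].

For disconnected centre the conjecture was known for particular families:

- $SL_n$ when the characteristic is not too small (Shoji [S3]);
- $SL_n$ and $SU_n$ for large $q$ (Bonnafé [B]);
- symplectic and orthogonal groups for large odd $q$ (Waldspurger [W]).

To my knowledge the general case, which includes the spin groups, was open; compare [L7].

In [L6, §3], Lusztig uses the classification to match unipotent character sheaves with unipotent representations, and describes the former as limits of the latter. Theorem 6.1 below attaches an irreducible representation to every character sheaf, unipotent or not, by a convolution construction.

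We also prove the following. The notation is recalled in §2 and §7.

**Theorem B.** *Let $G$ be connected reductive over $\overline{\mathbb F}_p$.*

*(a) For every Frobenius map $F$, every $F$-stable Levi subgroup $L$ and every $F$-stable cuspidal character sheaf $A_0$ on $L$, we have $R_L^G(\chi_{A_0})=\chi_{\operatorname{ind}A_0}$.*

*(b) There is an integer $N\geq1$, depending only on $G$, such that $N\langle\chi_A,V\rangle$ is an algebraic integer for all Frobenius maps $F$, all $F$-stable character sheaves $A$ and all $V\in\operatorname{Irr}(G^F)$.*

*(c) Given $F$ and $A$, there is an $M$ such that, for all large primes $r\equiv1\pmod M$, Glauberman descent takes the characteristic function of $A$ on $G^{F^r}$ to $\chi_A$.*

Part (a) was known for large $q$ (Lusztig [L4]) and for connected centre (Shoji). Geck [G] records the general case as open. Part (c) is Geck's Conjecture 2.8 in [G], except that we do not obtain his explicit modulus or his uniform bound on $r$. He proves a version of it for large $p$ and $q$.

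Parts (a) and (c), and part (b) for small $q$, use a recent theorem of Cotner [C], which relies on [GRV]. Theorem A uses only published results.

We do not compute the $\zeta_A$. Nor do we compare the Shintani descents with the explicit formula for almost characters proposed in [L7].

**Method.** We fix one large split Frobenius map $\Phi$ and let the other Frobenius map $F^n$ vary. We construct a single representation $\delta$ of $G^\Phi\rtimes\langle F\rangle$ which plays the role of the regular character of $G^{F^n}$ for every $n$. Convolving $A$ with $\delta$ gives a virtual character $\Theta$.

The quotient $\Theta(gF^n)/|G^{F^n}|$ has norm one, and its denominators involve only finitely many primes. The Hadamard quotient theorem then forces it to be an irreducible character up to sign. The case $n=1$ gives Theorem A.

## 2. Preliminaries

### 2.1. Conventions

Groups are over $\overline{\mathbb F}_p$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$, and write $\overline{\mathbb Z}$ for the ring of algebraic integers. We use the same letter for a representation and its character.

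Fix a pinning of $G$, with Borel subgroup $B=TU$ and Weyl group $W$. It determines a split Frobenius map $F_0$ over $\mathbb F_p$ and the Tits representatives $\dot w$. A Frobenius map is *pinned* if it is $\gamma F_0^r$ for a pinned automorphism $\gamma$ of finite order. Every Frobenius map is conjugate to a pinned one by an inner automorphism, so we may assume that $F$ is pinned. Then $F$ commutes with $F_0$ and permutes the $\dot w$.

In a semidirect product, $\langle F\rangle$ always denotes an **infinite** cyclic group. Representations are finite-dimensional.

If $K$ is a complex with a Weil structure $F^*K\simeq K$, then $\chi_{K,n}$ is its trace function on the $F^n$-fixed points, and $\chi_K=\chi_{K,1}$.

### 2.2. The Shintani correspondence

Let $\Phi$ be a positive power of $F_0$. For $a\in G$ put
$$h=a\Phi(a)^{-1},\qquad g=a^{-1}F(a).\tag{2.1}$$
Then $h\in G^F$ if and only if $g\in G^\Phi$.

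By Lang's theorem, $h\Phi\leftrightarrow gF$ is a bijection between the $G^F$-classes in the coset $G^F\Phi$ and the $G^\Phi$-classes in the coset $G^\Phi F$. It preserves the orders of centralizers. Indeed, both sets parametrize the $G$-orbits of commuting pairs in $G\Phi\times GF$.

We identify the two spaces of invariant functions, and call the result $\mathcal C(\Phi,F)$. The two normalized Hermitian products agree. If $\Theta$ is a class function on $G^\Phi\rtimes\langle F\rangle$, we write $\Theta_n\in\mathcal C(\Phi,F^n)$ for its restriction to $G^\Phi F^n$.

**Lemma 2.1.** *Let $A$ be a conjugation-equivariant perverse sheaf on $G$ with a Weil structure, and let $\delta$ be a character of $G^\Phi\rtimes\langle F\rangle$. There is a virtual character $\Theta$ of this group such that, for all $n\geq1$ and $h\in G^{F^n}$,*
$$\Theta_n(h\Phi)=\sum_{x\in G^{F^n}}\chi_{A,n}(x)\,\delta_n(x^{-1}h\Phi).$$

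*Proof.* The twisted action $a\cdot h=ah\Phi(a)^{-1}$ of $G$ on itself is transitive. The stabilizer of $1$ is $G^\Phi$. So taking the dual of the stalk at $1$ identifies Weil sheaves equivariant for this action with representations of $G^\Phi\rtimes\langle F\rangle$.

Let $\mathcal L_\delta$ correspond to $\delta$. The trace of $F^n$ on its stalk at $h=a\Phi(a)^{-1}\in G^{F^n}$ is $\delta(a^{-1}F^n(a)F^n)=\delta_n(h\Phi)$.

Multiplication $\operatorname{m}:G\times G\to G$ is equivariant for conjugation on the first factor and the twisted action on the second factor and the target. Hence the cohomology sheaves of $\operatorname{m}_!(A\boxtimes\mathcal L_\delta)$ correspond to representations. Let $\Theta$ be their alternating sum, and apply the trace formula. ∎

### 2.3. Results on character sheaves

We use the following results of Lusztig. They hold in every characteristic, by the cleanness theorem [L5].

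**(F1)** [L3, §25]. An $F$-stable character sheaf $A$ has a *normalized* Weil structure, unique up to a root of unity. This means that, on the standard dense open subset of its support, the eigenvalues of $F^n$ on stalks are roots of unity times $q^{nc/2}$, where $c$ is the codimension of the support. We always use such structures. They remain normalized when $F$ is replaced by a power. The $\chi_A$ take values in $\mathbb Q^{\mathrm{ab}}$ and form an orthonormal basis of the class functions on $G^F$.

**(F2)** [L2, §2], [L3, 7.11, 23.1]. Let $L$ be connected reductive and let $Z=Z(L)^\circ$. The cuspidal character sheaves of $L$ are exactly the extensions by zero of $\mathcal E[\dim\Sigma]$, for $(\Sigma,\mathcal E)$ an irreducible cuspidal pair. Moreover:

- $\Sigma$ is the preimage of an isolated class of $L/Z$, and $\mathcal E$ transforms under $Z$ by a Kummer local system.
- For $x\in\Sigma$, the group $Z_L(x)^\circ/Z$ is unipotent.
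- If $\sigma$ is semisimple and $C$ is a unipotent class of $Z_L(\sigma)^\circ$ with $\sigma C\subset\Sigma$, then the pullback of $\mathcal E$ to $C$ is a direct sum of cuspidal local systems.

**(F3)** [L3, 10.4–10.6]. For every $F$-stable character sheaf $A$,
$$\chi_A=|\mathcal W|^{-1}\sum_{w\in\mathcal W}a_w\,\chi_{\operatorname{ind}A_w}.$$
Here $|\mathcal W|$ divides $|W|$, each $A_w$ is an $F$-stable cuspidal character sheaf on an $F$-stable Levi subgroup $L_w$, and $a_w$ is the trace of the inverse of Frobenius on $\operatorname{Hom}(A,\operatorname{ind}A_w)$. With normalized structures, this operator has roots of unity as eigenvalues. So $a_w\in\overline{\mathbb Z}$.

**(F4)** [L4, 1.14, 9.2]. There is a constant $q_0$, depending only on $G$, such that Theorem B(a) holds when $q\geq q_0$.

Two further results are quoted where they are needed, in §4.1 and §6.2.

## 3. A rigidity lemma

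We use the **Hadamard quotient theorem** of Pourchet and van der Poorten [vdP], [R]:

> If $a(j)$ and $b(j)$ are complex linear recurrence sequences, and $a(j)/b(j)$ is defined and lies in a fixed finitely generated ring for all large $j$, then $a(j)/b(j)$ agrees with a linear recurrence sequence for large $j$.

**Lemma 3.1.** *Let $\Gamma$ be a finite group with an automorphism $F$, and let $\Theta$ be a virtual character of $\tilde\Gamma=\Gamma\rtimes\langle F\rangle$. Let*
$$b(n)=\beta_0^n+\sum_{i=1}^s n_i\beta_i^n,\qquad n_i\in\mathbb Z,\quad 0<|\beta_i|<|\beta_0|,$$
*be nonzero for all $n\geq1$. Put $\Psi(gF^n)=\Theta(gF^n)/b(n)$. Suppose that, for some $N\geq1$ and all large $n$:*

1. *$\Psi(gF^n)\in\overline{\mathbb Z}[1/N]$ for all $g\in\Gamma$;*
2. *$\sum_{g\in\Gamma}|\Psi(gF^n)|^2=|\Gamma|$.*

*Then there are a sign $\varepsilon$ and a unitary representation $\pi$ of $\tilde\Gamma$, irreducible on $\Gamma$, such that $\Psi(gF^n)=\varepsilon\pi(gF^n)$ for all $g\in\Gamma$ and **all** $n\geq1$.*

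*Proof.* Choose $d\geq1$ such that $z=F^d$ is central. Fix $y=gF^r$ with $1\leq r\leq d$. The sequences $\Theta(yz^j)$ and $b(r+dj)$ are finite linear combinations of exponentials in $j$.

For large $j$ their quotients are algebraic, and they lie in a fixed finitely generated field. So they lie in a fixed number field $K$. By (1) they lie in $\mathcal O_K[1/N]$. The Hadamard quotient theorem gives
$$\Psi(yz^j)=\sum_\mu P_{y,\mu}(j)\,\mu^j\tag{3.1}$$
for large $j$, with polynomials $P_{y,\mu}$ and finitely many $\mu\in\mathbb C^\times$.

An identity between exponential polynomials that holds for large $j$ holds for all $j\in\mathbb Z$. So the right side of (3.1) defines a class function on all of $\tilde\Gamma$, whose product with $b$ is $\Theta$. It therefore agrees with $\Psi$ for all $n\geq1$, and we again call it $\Psi$.

For the same reason, (2) holds for all $n\in\mathbb Z$. Thus (3.1) is bounded on $\mathbb Z$. Hence the $P_{y,\mu}$ are constants, and only $\mu$ with $|\mu|=1$ occur.

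The $\mu$-component of $\Psi$ is a class function on which $z$ acts by $\mu$. After twisting by a unitary character of $\langle F\rangle$, it becomes a class function on the finite group $\tilde\Gamma/\langle z\rangle$. So $\Psi=\sum c_\pi\pi$ is a finite linear combination of unitary irreducible characters. These characters are orthonormal for the mean over $n$ of the inner products on the cosets $\Gamma F^n$. By (2),
$$\sum_\pi|c_\pi|^2=1.$$

Regard each $\beta_i$ as the character $gF^n\mapsto\beta_i^n$. Since $|\beta_i|<|\beta_0|$ for $i>0$, the coefficient of the irreducible character $\beta_0\otimes\pi$ in $\Theta=b\Psi$ is exactly $c_\pi$. So every $c_\pi$ is an integer, and $\Psi=\pm\pi$ for a single $\pi$.

Finally, $\pi$ does not vanish identically on $\Gamma F$. By Clifford theory for a cyclic quotient, $\pi|_\Gamma$ is irreducible. ∎

## 4. The regular characters of all the $G^{F^n}$ at once

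### 4.1. Level and admissibility

Fix an integer $e$ prime to $p$. Let $T[e]$ be the group of $e$-torsion points of $T$. A character $\theta$ of $T[e]$ defines a Kummer local system on $T$. Pull it back along $B\dot wB=UT\dot wU\to T$, and call the result $\mathcal L_{w,\theta}$. Let $I_{w,\theta}$ be its intersection cohomology extension, placed so that it restricts to $\mathcal L_{w,\theta}$ in degree $0$. We extend both by zero to $G$.

Let $\Phi$ be the split Frobenius map over $\mathbb F_Q$, where $e\mid Q-1$. We normalize $\mathcal L_{w,\theta}$ so that its trace function on $G^{\Phi^k}$ is
$$f_{w,\theta}(x)=\theta\big(t^{(Q^k-1)/e}\big)\quad\text{for }x\in Ut\dot wU,\qquad f_{w,\theta}=0\text{ outside }B\dot wB.$$

Call $\Phi$ *$e$-admissible* if, in addition, the following two conditions hold.

- $(-1)^{(Q-1)/e}=1$ in $\mathbb F_Q$.
- There are polynomials $P_{y,w,\theta}\in\mathbb Z[u]$ such that, for every $k\geq1$, the trace function of $I_{w,\theta}$ on $G^{\Phi^k}$ is
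$$c_{w,\theta}=f_{w,\theta}+\sum_{y<w,\ y^{-1}\theta=w^{-1}\theta}P_{y,w,\theta}(Q^k)\,f_{y,\theta}.\tag{4.1}$$

Every sufficiently divisible power of $F_0$ is $e$-admissible. This is the description of monodromic intersection cohomology by Kazhdan–Lusztig polynomials [L1, Theorem 1.24]; see also [LY]. Powers of an admissible map are admissible. Note that admissibility does not involve $F$.

An irreducible character $V$ of $G^F$ has *level $e$* if it occurs in a Deligne–Lusztig character $R_S^G(\psi)$ with $\psi^e=1$. Write $\operatorname{Irr}_e(G^F)$ for the set of these. By [DL, 6.3], such a $V$ occurs in no $R_S^G(\psi)$ with $\psi^e\neq1$.

**Proposition 4.1.** *Let $\Phi$ be $e$-admissible and let $F$ be any pinned Frobenius map.*

*(a) Every $V\in\operatorname{Irr}_e(G^F)$ has a distinguished extension $\tilde V$ to $G^F\rtimes\langle\Phi\rangle$, in which $\Phi$ has finite order. The distinguished extension for $\Phi^k$ is the restriction of the one for $\Phi$.*

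*(b) There is a character $\delta$ of $G^\Phi\rtimes\langle F\rangle$ such that, for every $n\geq1$,*
$$\delta_n=\sum_{V\in\operatorname{Irr}_e(G^{F^n})}V(1)\,\tilde V\qquad\text{in }\mathcal C(\Phi,F^n).$$

The proof occupies the rest of this section. Sections 4.2–4.4 follow the treatment of Shintani descent for principal series due to Lusztig [L1, Ch. 2], Asai, and Digne–Michel [DM]. We give the details because we need one $\Phi$ that works for all $F$, with no assumption on the centre.

### 4.2. Hecke algebras

Put $\Gamma_k=G^{\Phi^k}$. Identify a function $f$ on $\Gamma_k$ with the element $|B^{\Phi^k}|^{-1}\sum_x f(x)x$ of $\mathbb C[\Gamma_k]$. Let $\eta$ be the averaging idempotent of the subgroup $U^{\Phi^k}(T^{\Phi^k})^e$. The $f_{w,\theta}$ form a basis of $\eta\,\mathbb C[\Gamma_k]\,\eta$.

Put $1_\theta=f_{1,\theta}$ and $T_w=\sum_\theta f_{w,\theta}$, so that $f_{w,\theta}=1_\theta T_w$. The $1_\theta$ are orthogonal idempotents. With $u=Q^k$, the usual Yokonuma relations read
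$$T_w1_\theta=1_{w\theta}T_w,\qquad T_wT_{w'}=T_{ww'}\ \text{ when lengths add},$$
$$T_s^2=u+(u-1)\sum_{\theta\circ\alpha_s^\vee=1}1_\theta T_s .$$
The first admissibility condition removes the sign from the last relation.

The structure constants are polynomials in $u$. So they define an algebra $\mathcal H(u)$ for every real $u>0$. At $u=1$, the $T_w$ form a copy of $W$.

The algebra $\mathcal H(u)$ has an antilinear anti-involution with $1_\theta^*=1_\theta$ and $T_w^*=T_{w^{-1}}$. Consider the trace $f_{w,\theta}\mapsto\delta_{w,1}$. For the associated Hermitian form the $f_{w,\theta}$ are orthogonal, with squared norms $u^{\ell(w)}>0$. Hence $\mathcal H(u)$ is semisimple. The map $F$ acts on it by an automorphism of finite order, permuting the basis independently of $u$.

Let $\mathcal A$ be the ring of complex-valued real-analytic functions on $(0,\infty)$ that are algebraic over $\mathbb Q(u)$. It is stable under complex conjugation and under inversion of nowhere vanishing functions. A nonzero element of $\mathcal A$ has finitely many zeros, and has a limit in $\mathbb C\cup\{\infty\}$ as $u\to\infty$. Its values at rational points are algebraic numbers of bounded degree.

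By Tits's deformation argument, the simple $\mathcal H(u)$-modules come in families $E(u)$ whose characters lie in $\mathcal A$. The same holds for crossed products of $\mathcal H(u)$ with finite cyclic groups. For each $F$-stable family $E$, choose in this way an extension on which $F$ has finite order.

The module
$$\rho_{E,k}=\mathbb C[\Gamma_k]\eta\otimes_{\mathcal H(Q^k)}E(Q^k)$$
is a representation of $\Gamma_k\rtimes\langle F\rangle$ with finite image. It is irreducible on $\Gamma_k$. Let $\varphi_{E,k}\in\mathcal C(\Phi^k,F)$ be the complex conjugate of its character on $\Gamma_kF$. For fixed $k$, the $\varphi_{E,k}$ are orthonormal.

For $f\in\mathcal H(Q^k)$ define
$$\operatorname{Av}f(gF)=|B^{\Phi^k}|^{-1}\sum_{x\in\Gamma_k}f\big(x^{-1}gF(x)\big).$$
For a unitary representation $\rho$ of $\Gamma_k\rtimes\langle F\rangle$ we have $\langle\operatorname{Av}f,\bar\rho\rangle=\operatorname{Tr}(fF,\eta\rho)$. Therefore
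$$\operatorname{Av}f=\sum_{E\ F\text{-stable}}\operatorname{Tr}\big(fF,E(Q^k)\big)\,\varphi_{E,k}.\tag{4.2}$$
Writing $\mathcal H(Q^k)$ as a sum of matrix algebras, we deduce
$$\langle\operatorname{Av}f,\operatorname{Av}f'\rangle=\operatorname{Tr}\big(a\mapsto f\,F(a)\,f'^*\ \text{ on }\mathcal H(Q^k)\big).\tag{4.3}$$

### 4.3. Deligne–Lusztig varieties

Call $(w,\theta)$ *fixed* if $\theta$ is fixed by $wF$. If $(w,\theta)$ is not fixed, then $f_{w,\theta}F$ has trace zero on every $E(u)$. If $(w,\theta)$ is fixed, then so is every pair $(y,\theta)$ occurring in (4.1).

Let $(w,\theta)$ be fixed. The pullback of $\mathcal L_{w,\theta}$ under the Lang map $x\mapsto x^{-1}F(x)$ is equivariant for right translation by $B$. So it descends to a local system $\mathcal L^\flat_{w,\theta}$ on the Deligne–Lusztig variety $X_w\subset G/B$.

Kummer local systems fixed by $wF$ correspond to characters of $T^{wF}$, and this correspondence preserves orders. Thus the virtual $G^F$-modules
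$$R_{w,\theta}=\sum_i(-1)^iH^i_c(X_w,\mathcal L^\flat_{w,\theta})$$
run, as $\theta$ varies, through the Deligne–Lusztig characters $R^G_{T_w}(\psi)$ with $\psi^e=1$. Here and below, we turn actions by pullback into left actions by transposing.

Let $M^i_{w,\theta}$ be the $i$-th intersection cohomology group of $\overline X_w$ with coefficients in $\mathcal L^\flat_{w,\theta}$. The group $G^F\rtimes\langle\Phi\rangle$ acts on all these spaces. We claim that, for $h\in G^F$ and $k\geq1$,
$$\begin{aligned}\sum_i(-1)^i\operatorname{Tr}\big(h\Phi^k,H^i_c(X_w,\mathcal L^\flat_{w,\theta})\big)&=\operatorname{Av}f_{w,\theta}(h\Phi^k),\\ \sum_i(-1)^i\operatorname{Tr}\big(h\Phi^k,M^i_{w,\theta}\big)&=\operatorname{Av}c_{w,\theta}(h\Phi^k).\end{aligned}\tag{4.4}$$

To see this, write $h=a\Phi^k(a)^{-1}$ and $g=a^{-1}F(a)$. The fixed points of $h\Phi^k$ on $G/B$ are the points $axB$ with $x\in\Gamma_k/B^{\Phi^k}$. The Lang map sends $ax$ to $x^{-1}gF(x)$. It is étale, so pullback along it commutes with intersection cohomology extension. The trace formula now gives both identities.

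### 4.4. The extensions $\tilde V$

By (4.1), (4.3) and (4.4), for any two fixed pairs the sum
$$\sum_{i,j}(-1)^{i+j}\operatorname{Tr}\Big(\Phi^k,\big(M^i_{w,\theta}\otimes\overline{M^j_{w',\theta'}}\big)^{G^F}\Big)$$
is a polynomial in $Q^k$. The bar denotes the complex conjugate representation.

By purity [BBD], the eigenvalues in the $(i,j)$ term have absolute value $Q^{(i+j)/2}$. Eigenvalues of the same absolute value occur with the same sign, so none cancel. Hence every eigenvalue in the $(i,j)$ term equals $Q^{(i+j)/2}$.

Rescale $\Phi$ on $M^i_{w,\theta}$ by $Q^{-i/2}$, semisimplify, and take the direct sum over all $i$ and all fixed pairs. This gives a unitary representation $M$ of $G^F\rtimes\langle\Phi\rangle$. We have just shown that $\Phi$ acts trivially on
$$(M\otimes\overline M)^{G^F}=\operatorname{End}_{G^F}(M).$$
By the double centralizer theorem, $\Phi$ acts on $M$ as an element of $\mathbb C[G^F]$.

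So each irreducible $G^F$-constituent $V$ of $M$ has a unitary extension $\tilde V$ such that $M$ is a direct sum of copies of the $\tilde V$. This construction is compatible with replacing $\Phi$ by a power.

Inverting the unitriangular system (4.1), we obtain polynomials $p_{w,\theta,V}$ with integer coefficients such that
$$\operatorname{Av}f_{w,\theta}=\sum_Vp_{w,\theta,V}(Q^{k/2})\,\tilde V\qquad\text{in }\mathcal C(\Phi^k,F),\quad k\geq1.\tag{4.5}$$
Evaluate at $h\Phi^k$ and use the first line of (4.4). Both sides are linear combinations of exponentials in $k$, so we may put $k=0$. This gives
$$p_{w,\theta,V}(1)=\langle R_{w,\theta},V\rangle .\tag{4.6}$$
In particular, every $V$ of level $e$ occurs in $M$.

### 4.5. Specialization to $u=1$

Fix a constituent $V$ of $M$. Consider the linear system, indexed by the fixed pairs,
$$\sum_E\operatorname{Tr}\big(f_{w,\theta}F,E(u)\big)\,b_{E,V}(u)=p_{w,\theta,V}(\sqrt u).\tag{4.7}$$
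At $u=Q^k$ it has the solution $\langle\varphi_{E,k},\tilde V\rangle$, by (4.2) and (4.5).

For every $u>0$, the functionals $f\mapsto\operatorname{Tr}(fF,E(u))$ are linearly independent. So the coefficient matrix $D$ has the left inverse $(D^*D)^{-1}D^*$, whose entries lie in $\mathcal A$. Applying it gives functions $b_{E,V}\in\mathcal A$ with
$$b_{E,V}(Q^k)=\langle\varphi_{E,k},\tilde V\rangle .$$
They satisfy (4.7) at infinitely many points, hence identically. The left inverse also shows that each $\varphi_{E,k}$ lies in the span of the $\tilde V$.

Write $\tilde V(h\Phi^k)=\omega^kV^0(h\Phi^k)$, where $V^0$ is an extension with finite image. The number $\omega$ is algebraic and $|\omega|=1$.

**Claim.** *If $b=b_{E,V}$ is not identically zero, then $b$ is constant and $\omega$ is a root of unity.*

The numbers $\omega^kb(Q^k)=\langle\varphi_{E,k},V^0\rangle$ have bounded degree over $\mathbb Q$. Computing the inner product on $G^F\Phi^k$ shows that they lie in $|G^F|^{-1}\overline{\mathbb Z}$. Both functions have norm one and cyclotomic values, so all Galois conjugates of these numbers have absolute value at most $1$. There are only finitely many numbers with these three properties.

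So $|b(Q^k)|$ takes finitely many values, and it is nonzero for large $k$. Hence the limit of $b$ at $\infty$ is finite and nonzero. It follows that the sequence $\omega^k$ has finitely many limit points, so $\omega$ is a root of unity. Then $b$ takes some value infinitely often, and is constant. This proves the claim.

If $V$ has level $e$, then some $b_{E,V}(1)$ is nonzero, by (4.6) and (4.7). So $\Phi$ has finite order in $\tilde V$. This proves Proposition 4.1(a).

Write $\varphi_E=\varphi_{E,1}$. Since $b_{E,V}(1)=b_{E,V}(Q)$, equation (4.7) at $u=1$ gives
$$\sum_V\langle R_{w,\theta},V\rangle\,\tilde V=\sum_{E\ F\text{-stable}}\operatorname{Tr}\big(f_{w,\theta}F,E(1)\big)\,\varphi_E .\tag{4.8}$$

### 4.6. Construction of $\delta$

Let $\mathcal S$ be the coinvariant algebra of $W$ acting on $X_*(T)\otimes\mathbb C$, with the action of $F$ induced from $X_*(T)$. The degree formula for Deligne–Lusztig characters can be written $R_{w,\theta}(1)=\operatorname{Tr}(wF,\mathcal S)$. Projecting the formula [DL, 7.5] for the regular character to level $e$ gives
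$$\sum_{V\in\operatorname{Irr}_e(G^F)}V(1)\,V=|W|^{-1}\sum_{(w,\theta)\text{ fixed}}\operatorname{Tr}(wF,\mathcal S)\,R_{w,\theta}.$$
Apply (4.8), and use $\sum_\theta f_{w,\theta}=w$ in $\mathcal H(1)$. We obtain
$$\sum_{V\in\operatorname{Irr}_e(G^F)}V(1)\,\tilde V=\sum_{E\ F\text{-stable}}\operatorname{Tr}\big(F,(\mathcal S\otimes E(1))^W\big)\,\varphi_E .\tag{4.9}$$
Each term on the right is independent of the chosen extension of $E$. Formula (4.9) holds for every pinned Frobenius map, and in particular for every $F^n$.

Now let $E$ be any family of simple modules, and let $d$ be the size of its $F$-orbit. Extend $E$ so that $F^d$ acts with finite order. Then
$$(\mathcal S\otimes E(1))^W\otimes\rho_{E,1}^\vee$$
is a representation of $G^\Phi\rtimes\langle F^d\rangle$, with $G^\Phi$ acting trivially on the first factor. Induce it to $G^\Phi\rtimes\langle F\rangle$.

On $G^\Phi F^n$ the induced character vanishes unless $d\mid n$. If $d\mid n$, it is the sum of those terms of (4.9) for $F^n$ that belong to the orbit of $E$. Let $\delta$ be the sum of these induced characters, one for each orbit. This proves Proposition 4.1(b). ∎

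## 5. The coefficients $\langle\chi_A,V\rangle$ for large $q$

### 5.1. Level

Suppose that $w\theta=\theta$. The pullback of $I_{w,\theta}$ under $(g,x)\mapsto x^{-1}gx$ descends to $G\times G/B$. Let $\overline K_{w,\theta}$ be its direct image on $G$.

By [L3, §12], every character sheaf $A$ is a direct summand of a shift of some $\overline K_{w,\theta}$, for some $e$. We then say that $A$ has *level $e$*. It then also has level $e'$ for every multiple $e'$ of $e$ that is prime to $p$.

**Lemma 5.1.** *If $A$ is $F$-stable of level $e$ and $q\geq q_0$, then $\chi_A$ lies in the span of $\operatorname{Irr}_e(G^F)$.*

*Proof.* Let $V$ be irreducible and not of level $e$. Then $V$ occurs in some $R_S^G(\psi)$ with $\psi^e\neq1$. By (F4), $R_S^G(\psi)=\pm\chi_K$, where $K$ is induced from the Kummer local system $\mathcal L_\psi$.

It suffices to show that the convolution $\overline K_{w,\theta}*K$ is zero. For then $\chi_A*R_S^G(\psi)=0$, which forces $\langle\chi_A,V\rangle=0$.

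Up to shift, the stalk of this convolution at $h$ is the compactly supported cohomology of the variety of triples $(b,B',xB)$, where $B'$ is a Borel subgroup and $b\in B'$, with coefficients in
$$I_{w,\theta}(x^{-1}hb^{-1}x)\otimes\mathcal L_\psi(b).$$
Fix $B'$ and $x$. Choose a maximal torus $S'\subset B'\cap xBx^{-1}$, and let it act on $B'$ by left translation.

On each orbit, the cohomology sheaves of the first factor are sums of Kummer local systems of order dividing $e$. The second factor is a Kummer local system whose order does not divide $e$. A nontrivial Kummer local system on a torus has no compactly supported cohomology. So the stalk vanishes. ∎

### 5.2. Denominators

Let $R$ be $\overline{\mathbb Z}$ or $\overline{\mathbb Z}[1/p]$. Consider the following statement.

> $(U_R)$ For every simply connected semisimple group $H$ there is $N_H\geq1$ such that $N_H\langle\chi_A,V\rangle\in R$ for all Frobenius maps $F$ of $H$, all $F$-stable cuspidal character sheaves $A$ supported on unipotent elements, and all $V\in\operatorname{Irr}(H^F)$.

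**Proposition 5.2.** *(a) $(U_R)$ holds for $R=\overline{\mathbb Z}[1/p]$.*

*(b) Assume $(U_R)$. Then there is $N\geq1$, depending only on $G$, with the following property. If the formula of Theorem B(a) holds for $(G,F)$, then $N\langle\chi_A,V\rangle\in R$ for all $F$-stable character sheaves $A$ and all $V\in\operatorname{Irr}(G^F)$. In particular this is so when $q\geq q_0$.*

*Proof.* (a) By (F2),
$$\langle\chi_A,V\rangle=\sum_u\frac{\chi_A(u)\overline{V(u)}}{|Z_H(u)^F|},$$
where $u$ runs over representatives of the $H^F$-classes in a single unipotent class. The numerators are algebraic integers. Since $Z_H(u)^\circ$ is unipotent, each denominator is a power of $p$ times a divisor of $|Z_H(u)/Z_H(u)^\circ|$. There are finitely many unipotent classes.

(b) By (F3) and adjunction, $|W|\langle\chi_A,V\rangle$ is a $\overline{\mathbb Z}$-linear combination of numbers $\langle\chi_{A_w},{}^*R^G_{L_w}V\rangle$. Each ${}^*R^G_{L_w}V$ is a virtual character. So it suffices to treat a cuspidal $A$ on a Levi subgroup $L$, with $V\in\operatorname{Irr}(L^F)$.

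Use the notation of (F2), and put $\bar L=L/Z$. Both $\chi_A$ and $V$ transform under $Z^F$ by a linear character. If these characters differ, the inner product is zero. Otherwise $\chi_A\overline V$ descends to $\bar L^F=L^F/Z^F$, and the Jordan decomposition gives
$$\langle\chi_A,V\rangle=\sum_{\bar\sigma}\frac1{|Z_{\bar L}(\bar\sigma)^F|}\sum_u\chi_A(\sigma u)\overline{V(\sigma u)}.\tag{5.1}$$
Here $\bar\sigma$ runs over representatives of the $\bar L^F$-classes of semisimple parts of elements of $(\Sigma/Z)^F$. The element $\sigma\in L^F$ is a lift of $\bar\sigma$, and $u$ runs over the unipotent elements of $(Z_L(\sigma)^\circ)^F$.

Fix $\sigma$. The group $Z_{\bar L}(\bar\sigma)^\circ$ is semisimple, because $\bar\sigma$ is isolated. Let $H$ be its simply connected cover. The natural map $H\to Z_L(\sigma)^\circ$ is bijective on unipotent elements. We make three observations.

- We have $|Z_{\bar L}(\bar\sigma)^F|=c\,|H^F|$, where $c$ divides $|W|$.
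- Since $\sigma$ is central in $Z_L(\sigma)^\circ$, the function $u\mapsto V(\sigma u)$ is the restriction of a $\overline{\mathbb Z}$-linear combination of characters of $H^F$.
- By (F2), the function $u\mapsto\chi_A(\sigma u)$ is a linear combination of functions $\chi_{A'}$, with $A'$ cuspidal on $H$ and supported on unipotent elements. Up to sign, the coefficients are traces of Frobenius on multiplicity spaces. We have $\dim L-\dim\Sigma=\dim Z_H(u)$, and all Weil structures are normalized. So the eigenvalues on these spaces are roots of unity, and the coefficients lie in $\overline{\mathbb Z}$.

Thus $|W|$ times (5.1) is a $\overline{\mathbb Z}$-linear combination of the numbers that appear in $(U_R)$. Only finitely many groups $H$ occur, up to isomorphism. ∎

## 6. The representation attached to a character sheaf

**Theorem 6.1.** *Let $A$ be a character sheaf of level $e$, let $\Phi$ be $e$-admissible, and let $F$ be a pinned Frobenius map that fixes $A$. There are a sign $\varepsilon$ and a representation $\pi$ of $G^\Phi\rtimes\langle F\rangle$, with finite image and irreducible on $G^\Phi$, such that the following holds for every $n\geq1$. The function $\chi_{A,n}$ lies in the span of $\operatorname{Irr}_e(G^{F^n})$, and*
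$$\varepsilon\,\pi_n=\sum_{V\in\operatorname{Irr}_e(G^{F^n})}\langle\chi_{A,n},V\rangle\,\tilde V\qquad\text{in }\mathcal C(\Phi,F^n).\tag{6.1}$$

### 6.1. Existence of a unitary $\pi$

Take $\delta$ from Proposition 4.1 and $\Theta$ from Lemma 2.1. The central element $\sum_x\chi_{A,n}(x)x^{-1}$ of $\mathbb C[G^{F^n}]$ acts on $V$ by the scalar $|G^{F^n}|\langle\chi_{A,n},V\rangle/V(1)$. Therefore
$$\Theta_n=|G^{F^n}|\,\Psi_n,\qquad\text{where}\quad\Psi_n=\sum_{V\in\operatorname{Irr}_e(G^{F^n})}\langle\chi_{A,n},V\rangle\,\tilde V .$$

We apply Lemma 3.1 with $\Gamma=G^\Phi$ and $b(n)=|G^{F^n}|$. By the order formula, $b$ has the required form, with $\beta_0=q^{\dim G}$.

The values of the $\tilde V$ are algebraic integers, by Proposition 4.1(a). So condition (1) holds for large $n$, by Proposition 5.2 with $R=\overline{\mathbb Z}[1/p]$.

The $\tilde V$ are orthonormal in $\mathcal C(\Phi,F^n)$. So condition (2) holds for large $n$, by (F1) and Lemma 5.1.

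Lemma 3.1 now gives (6.1) for all $n\geq1$, with $\pi$ unitary and irreducible on $G^\Phi$. Since $\pi_n$ has norm one, the projection of $\chi_{A,n}$ to the span of $\operatorname{Irr}_e(G^{F^n})$ has norm one. So $\chi_{A,n}$ lies in that span.

It remains to show that $\pi$ has finite image. Write $\pi(gF^n)=\mu^n\pi^0(gF^n)$, where $\pi^0$ has finite image and $|\mu|=1$. For $V\in\operatorname{Irr}(G^{F^n})$ put
$$c_V=\langle\chi_{A,n},V\rangle,\qquad d_V=\langle\pi^0_n,\tilde V\rangle,$$
with $d_V=0$ if $V$ is not of level $e$. Computing $d_V$ on the coset $G^\Phi F^n$, we get
$$c_V=\varepsilon\mu^nd_V,\qquad d_V\in|G^\Phi|^{-1}\overline{\mathbb Z},\qquad\sum_V|c_V|^2=\sum_V|d_V|^2=1.\tag{6.2}$$

Both $c_V$ and $d_V$ are cyclotomic. So $\mu\in\mathbb Q^{\mathrm{ab}}$, and all its conjugates have absolute value one. By Kronecker's theorem, it suffices to show that $\mu$ or $\mu^{-1}$ is an algebraic integer.

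### 6.2. Cuspidal sheaves supported on unipotent elements

Suppose first that $G$ is semisimple and simply connected, and that $A$ is given by a cuspidal pair $(C,\mathcal E)$ with $C$ unipotent.

The centre of $G$ acts on the stalks of $\mathcal E$ by a character. An element $x\in C$ is central in $Z_G(x)$, so it acts on $\mathcal E_x$ by a scalar $\lambda_A$. This is the invariant of [L6, 3.6]. We use the following consequence of the classification of cuspidal pairs [L2], [Sp].

**(F5)** *On an almost simple simply connected group, an irreducible cuspidal pair $(C,\mathcal E)$ with $C$ unipotent is determined by $\dim C$, its central character and $\lambda_A$.*

Indeed, there is at most one pair for each central character, unless the group is exceptional and $p$ is bad. In the remaining cases, pairs with the same central character and the same $\dim C$ have different values of $\lambda_A$; compare [L6, Theorem 3.7]. We need (F5) only to show that the scalars are roots of unity.

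Let $\tau$ be the pinned automorphism of $G$ that acts on $T$ by $-w_0$. It commutes with $F$, preserves each almost simple factor, and inverts the centre. Put $\iota(x)=\tau(x)^{-1}$, and consider the cuspidal pair $(\iota^{-1}C,\iota^*\mathcal E^\vee)$.

Since $\iota(gxg^{-1})=\tau(g)\iota(x)\tau(g)^{-1}$, an element $g$ acts on $\iota^*\mathcal E$ through $\tau(g)$. So $\iota^*$ inverts the central character. It also inverts $\lambda_A$, because $\tau(x)=\iota(x)^{-1}$. Dualizing inverts both again. By (F5), applied to each almost simple factor, the new pair is isomorphic to $(C,\mathcal E)$.

The new pair has a normalized Weil structure with trace functions $\overline{\chi_{A,n}}\circ\iota$. Hence
$$\overline{\chi_{A,n}}\circ\iota=\xi^n\chi_{A,n}$$
for a root of unity $\xi$. It follows that $\overline{c_V}=\xi^nc_{V\circ\tau}$. By (6.2),
$$1=\sum_Vc_V\overline{c_V}=\xi^n\mu^{2n}\sum_Vd_V\,d_{V\circ\tau}.$$
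So $\mu^{-2n}\in|G^\Phi|^{-2}\overline{\mathbb Z}$ for every $n\geq1$. Thus $\mu^{-1}$ is an algebraic integer, and $\mu$ is a root of unity.

Now (6.2) with $n=1$ shows that $|G^\Phi|\langle\chi_A,V\rangle\in\overline{\mathbb Z}$. The group $G$ has only finitely many such sheaves $A$, so one $e$ and one $\Phi$ serve for all of them. This $\Phi$ does not depend on $F$. We have proved that

$$(U_R)\text{ holds for }R=\overline{\mathbb Z}.\tag{6.3}$$

### 6.3. The general case

Let $G$ and $A$ be arbitrary. By (6.3) and Proposition 5.2(b), there is an $N$ such that $Nc_V\in\overline{\mathbb Z}$ for all large $n$ and all $V$. By (6.2),
$$\varepsilon\mu^n=\sum_Vc_V\overline{d_V}\ \in\ (N|G^\Phi|)^{-1}\overline{\mathbb Z}$$
for all large $n$. So $\mu$ is an algebraic integer, and hence a root of unity. This completes the proof of Theorem 6.1. ∎

## 7. Proofs of Theorems A and B

### Proof of Theorem A

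There are finitely many $F$-stable character sheaves. Choose $e$ such that all of them have level $e$. Choose $m_1$ such that $F^{m_1}$ is an $e$-admissible power of $F_0$.

By Proposition 4.1(a), there is a multiple $m_0$ of $m_1$ such that $F^{m_0}$ acts trivially in $\tilde V$ for every $V\in\operatorname{Irr}_e(G^F)$.

Let $m$ be a positive multiple of $m_0$, and put $\Phi=F^m$. Then $\tilde V(h\Phi)=V(h)$ for all $h\in G^F$. For an $F$-stable character sheaf $A$, Theorem 6.1 with $n=1$ gives
$$\varepsilon\,\pi(gF)=\sum_V\langle\chi_A,V\rangle\,V(h)=\chi_A(h),$$
where $g$ and $h$ are related by (2.1).

Put $\rho_A=\pi|_{G^{F^m}}$. This is an $F$-stable irreducible character. Since $\pi$ has finite image, it differs from the extension $\tilde\rho_A$ by a character of $\langle F\rangle$ of finite order. Hence $\operatorname{Sh}_m(\rho_A)=\zeta_A\chi_A$ for a root of unity $\zeta_A$.

The $\chi_A$ form an orthonormal basis of the class functions on $G^F$, by (F1). So do the $\operatorname{Sh}_m(\rho)$, by §2.2. Therefore $A\mapsto\rho_A$ is a bijection. ∎

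### Proof of Theorem B

Fix $F$. For all large primes $r$, the order of $G^{F^r}$ is prime to $r$ [C, Lemma 2.1]. *Glauberman descent* $\mathfrak G_r$ is then the following linear map from $F$-invariant class functions on $G^{F^r}$ to class functions on $G^F$. It sends an $F$-stable irreducible character to its Glauberman correspondent, multiplied by the Glauberman sign. It sends the sum over any nontrivial $F$-orbit of irreducible characters to zero.

Congruences below are modulo $r\overline{\mathbb Z}_{(r)}$. We use two facts.

- If $f$ has values in $\overline{\mathbb Z}_{(r)}$, then $\mathfrak G_r(f)\equiv f|_{G^F}$. This is Glauberman's congruence; see [G, Lemma 2.2].
- For large $r$, the map $\mathfrak G_r$ commutes with $R_L^G$. This is Cotner's theorem [C, Theorem 1.2], in the form [G, Lemma 3.2].

Let $K$ be a character sheaf or a complex $\operatorname{ind}A_0$, with its normalized Weil structure. Choose $M$ such that $\chi_K$ takes values in $\mathbb Q(\mu_M)$. At a rational point $g$ we have $\chi_{K,r}(g)=\sum\pm\alpha^r$, for finitely many algebraic numbers $\alpha$ independent of $r$. So, for large primes $r\equiv1\pmod M$,
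$$\chi_{K,r}(g)\equiv\chi_K(g)^r\equiv\chi_K(g).\tag{7.1}$$

(a) Let $K=\operatorname{ind}A_0$, and choose $M$ to work for both $K$ and $A_0$. Let $r\equiv1\pmod M$ be a large prime. By (F4), $\chi_{K,r}=R_L^G(\chi_{A_0,r})$.

The function $\chi_{A_0,r}$ has integral values. Lusztig induction introduces only denominators dividing the order of the finite Levi subgroup, which is prime to $r$. So $\chi_{K,r}$ has values in $\overline{\mathbb Z}_{(r)}$, and $R_L^G$ preserves congruences. Hence
$$\chi_K\equiv\mathfrak G_r(\chi_{K,r})=R_L^G\big(\mathfrak G_r(\chi_{A_0,r})\big)\equiv R_L^G(\chi_{A_0}).$$
The two ends do not depend on $r$, and they are congruent modulo infinitely many primes. So they are equal.

(b) Combine (a), (6.3) and Proposition 5.2(b).

(c) Given (b), this is the argument of [G, Proposition 4.1]. Let $r\equiv1\pmod M$ be a large prime, and let $b$ be the coefficient of an irreducible character in $\mathfrak G_r(\chi_{A,r})-\chi_A$.

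By (b), $Nb\in\overline{\mathbb Z}$. By (7.1) and Glauberman's congruence, $b\equiv0$. So $Nb/r$ is an algebraic integer. By (F1), all conjugates of $b$ have absolute value at most $2$. If $r>2N$, this forces $b=0$. ∎
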